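\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\DD{{\mathbb D}}
\def\LL{{\mathcal L}}
\def\MM{{\mathcal M}}
\def\one{{\mathbf 1}}
\def\e{\varepsilon}
\def\p{\partial}
\def\pb{\bar\partial}

\begin{document}
\title{Dirichlet energy and the second Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The second Lyapunov exponent $\lambda_2$ of the Hodge bundle is estimated for an arbitrary ergodic $SL(2,\R)$-invariant probability measure on the moduli space of translation surfaces of genus $g$. It is shown that $1-\lambda_2\geq c/(g^3\log g)$ with an absolute constant $c>0$, so that the smallest spectral gap of the Kontsevich--Zorich cocycle in genus $g$ decays polynomially. The estimate is derived from the subharmonicity, along Teichm\"uller discs, of the minimal energy in a semilinear elliptic problem. It holds for every translation surface in almost every direction.
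\end{abstract}

\maketitle

\section{Introduction}

The group $SL(2,\R)$ acts on the moduli space of holomorphic 1-differentials of genus $g\geq2$ and area one. With every ergodic invariant probability measure one associates the non-negative Lyapunov exponents $1=\lambda_1\geq\lambda_2\geq\dots\geq\lambda_g$ of the Hodge bundle along the diagonal flow. The exponent $\lambda_2$ governs the deviation of ergodic averages for interval exchanges and translation flows \cite{Z,F}, and the difference $1-\lambda_2$ is called the {\em spectral gap}. The sum of the exponents is given by an explicit formula \cite{KZ,EKZ}, but no such formula is available for $\lambda_2$.

The gap was shown to be positive by Veech \cite{V} for the Masur--Veech measures and by Forni \cite{F} in general. Athreya and Forni \cite{AF} obtained a bound that is uniform over each stratum. In the opposite direction, Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ} proved that the gap can be as small as $1/g$. This leads to the question of whether the gap is bounded below by a power of $g$ for all invariant measures at once. The argument of \cite{AF} relies on recurrence to compact sets. The known recurrence estimates (cf. \cite{MW}) proceed by induction on the number of short saddle connections and lose a factor at every step, so they do not give a polynomial bound. Here we answer the question by proving that
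$$1-\lambda_2\geq\frac{c}{g^3\log g}\,.$$
We do not determine the optimal power of $g$. The proof uses neither a lower bound for the lengths of saddle connections nor the classification of invariant measures. A small gap produces a subset of the surface that stays unmixed for a long time. To such a subset we assign a bounded subharmonic function on the Teichm\"uller disc, and we bound its Laplacian from below for as long as the subset is unmixed. The subharmonicity is akin to that of the Hodge norm \cite{F} and of the energy of harmonic maps \cite{T}. The lower bound comes from a suitable nonlinear term in the energy.

The paper is organized as follows. Section 2 collects four geometric lemmas with explicit dependence on the genus. In Section 3 we introduce the energy function, compute its Laplacian, and estimate the time during which a set can stay unmixed (Theorem 1). The main result (Theorem 2) is proved in Section 4. Section 5 deals with individual surfaces and with quadratic differentials.

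\section{Translation surfaces and Teichm\"uller discs}

Let $X=(S,\omega)$, where $S$ is a compact Riemann surface of genus $g\geq2$ and $\omega$ is a holomorphic 1-differential of area one. Away from the zeroes we write $\omega=dz=dx+i\,dy$. Integrals, the norms $\|\cdot\|_p$ and the area $|A|$ of a set refer to the measure $dx\,dy$. The notation $a\lesssim b$ means that $a\leq Cb$ with an absolute constant $C$; in particular, $C$ does not depend on $g$. Put
$$a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},$$
and let $k_\theta$ be the rotation by $\theta$. The {\em Teichm\"uller disc} of $X$ is the family
$$X_\tau=a_th_sX,\qquad \tau=s+i\sigma,\quad\sigma=e^{-2t}.$$
We regard all the $X_\tau$ as structures on one and the same surface, with the flat coordinates $x_\tau=e^t(x+sy)$, $y_\tau=e^{-t}y$ and the differential $\omega_\tau=dx_\tau+i\,dy_\tau$. They have the same zeroes, area measure and Sobolev space $W^{1,2}$. The Dirichlet integral of $X_\tau$ is
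\begin{equation}\label{dir}
D_\tau(\phi)=\int\left(\sigma\phi_x^2+\sigma^{-1}(\phi_y-s\phi_x)^2\right).
\end{equation}
We write $D$ for the Dirichlet integral of $X$ itself.

The {\em Hodge norm} $\|v\|_X$ of a class $v\in H^1(S,\R)$ is the least $L^2$-norm of a closed form that represents $v$. Hence the Hodge norms of $X$ and $bX$, $b\in SL(2,\R)$, differ by a factor of at most $\|b\|$. The minimum is attained at the harmonic form ${\rm Im}(f\omega)$, where $f\omega$ is holomorphic, and $\|v\|_X=\|f\|_2$. Let $H_0$ be the orthogonal complement to $[dx]$ and $[dy]$ for the intersection form. It is constant along the $SL(2,\R)$-orbit, and $v\in H_0$ if and only if $\int f=0$. For an ergodic invariant measure, $\lambda_2$ is the top Lyapunov exponent of $H_0$, with the Hodge norm, along the flow $a_t$.

\begin{lemma}\label{hodge}
Let $\|v\|_X=1$. Let ${\rm Im}(f\omega)$ and ${\rm Im}(f_\tau\omega_\tau)$ be the harmonic representatives of $v$ on $X$ and of $v/\|v\|_{X_\tau}$ on $X_\tau$. Then $u={\rm Re}\,f$ and $u_\tau={\rm Re}\,f_\tau$ satisfy
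$$\int u\,u_\tau\geq e^{-t}\|v\|_{X_\tau}-|s|-e^{-2t}.$$
\end{lemma}

\begin{proof}
Write $f=u+iu'$ and $f_\tau=u_\tau+iu'_\tau$. The closed form
$${\rm Im}(f\omega)=u\,dy+u'dx=e^t(u-su')\,dy_\tau+e^{-t}u'dx_\tau$$
represents $v$. Its scalar product on $X_\tau$ with the harmonic form $u_\tau dy_\tau+u'_\tau dx_\tau$ is therefore
$$\|v\|_{X_\tau}=e^t\int(u-su')u_\tau+e^{-t}\int u'u'_\tau.$$
It remains to use $\|f\|_2=\|f_\tau\|_2=1$.
\end{proof}

We measure the degeneration of $X$ by means of the hyperbolic metric of the closed surface $S$. Let $\ell_\gamma(X)$ be the hyperbolic length of a simple closed geodesic $\gamma$, put $\ell_0=2\,{\rm arsinh}\,1$, and define
$$R(X)=g+\sum_{\ell_\gamma(X)\leq\ell_0}\frac1{\ell_\gamma(X)}\,.$$
We use the collar theorem in the following form (\cite{B}, Theorem 4.1.6). The sum has at most $3g-3$ terms. Every point with hyperbolic injectivity radius ${\rm inj}\leq\ell_0/2$ lies in the collar of one of the corresponding geodesics $\gamma$, and there $\sinh({\rm inj})=\sinh(\ell_\gamma/2)\cosh\varrho$, where $\varrho$ is the distance to $\gamma$.

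\begin{lemma}\label{short}
For every $\e>0$ there is a constant $C_\e$ such that, for all $g$ and every $SL(2,\R)$-invariant probability measure $\nu$ in genus $g$,
$$\nu\{X:\ R(X)>C_\e\, g\log g\}\leq\e.$$
\end{lemma}

\begin{proof}
Let $\ell=\ell_0e^{-2t}$, $t\geq0$, and let $n_\ell(X)$ be the number of simple closed geodesics of length at most $\ell$. We first show that
\begin{equation}\label{nl}
\int n_\ell\,d\nu\lesssim g\ell.
\end{equation}
Let $L_\gamma(X)$ be the least flat length in the free homotopy class of $\gamma$. It is attained at a chain of saddle connections, and this chain remains geodesic under linear maps. Let $\theta_j$ be the directions of these saddle connections and $m_jL_\gamma(X)$ their lengths, so that $\sum m_j=1$. Then
$$\frac{L_\gamma(a_tk_\theta X)}{L_\gamma(X)}\geq e^t\sum m_j|\cos(\theta+\theta_j)|,\qquad
\frac{L_\gamma(a_{-t}k_\theta X)}{L_\gamma(X)}\geq e^t\sum m_j|\sin(\theta+\theta_j)|.$$
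Choose $\theta$ uniformly at random. The first sum is at most 1 and has mean $2/\pi$, so the first ratio is at least $e^t/2$ with probability at least $1/4$. If the second ratio is at most $2e^{-t}$, then the indices with $|\sin(\theta+\theta_j)|\leq4e^{-2t}$ have total weight at least $1/2$. By Markov's inequality this has probability at most $8e^{-2t}$.

Denote by $N(X)$ the number of $\gamma$ with $\ell_\gamma(X)\leq\ell$ and $L_\gamma(a_tX)\geq e^tL_\gamma(X)/2$. Rotation invariance of $\nu$ gives $\int N\,d\nu\geq\frac14\int n_\ell\,d\nu$. An $e^{2t}$-quasiconformal map changes hyperbolic lengths by a factor of at most $e^{2t}$ \cite{W}. Hence every $\gamma$ counted by $N(a_{-t}X)$ satisfies $\ell_\gamma(X)\leq\ell_0$ and $L_\gamma(a_{-t}X)\leq2e^{-t}L_\gamma(X)$. Invariance under $a_{-t}$ and under rotations now gives $\int N\,d\nu\leq8e^{-2t}(3g-3)$, which proves (\ref{nl}).

By (\ref{nl}), for a small absolute $c$ the surfaces with a geodesic shorter than $c\e/g$ have measure at most $\e/2$. Each dyadic range of lengths between $c\e/g$ and $\ell_0$ contributes $\lesssim g$ to the mean of $R$. The lemma follows from Markov's inequality.
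\end{proof}

The quantity $R(X)$ will enter through a lower bound for capacities.

\begin{lemma}\label{cap}
Let $0<\alpha\leq1/2$, and let $f\in W^{1,2}$ be a real function with $\|f\|_1\leq\alpha$ and $|\{f>0.7\}|\geq\alpha/4$. Then $D(f)\gtrsim1/R(X)$.
\end{lemma}

\begin{proof}
By approximation in $W^{1,2}$, it suffices to treat a Morse function with
$$|\{f>0.69\}|\geq\alpha/5,\qquad|\{f>0.6\}|\leq7\alpha/4\leq7/8.$$
Call a regular value $q\in(0.6,0.69)$ {\em essential} if the level set $\{f=q\}$ has a non-contractible component. Either the essential or the inessential values have measure at least $0.045$.

Suppose the former. Divide the hyperbolic length element by $\iota_h=\min({\rm inj},\ell_0/2)$. A non-contractible closed curve through $p$ has hyperbolic length at least $2\iota_h(p)$, and $\iota_h$ is 1-Lipschitz, so the new length of the curve is at least $1/2$. The new area of $S$ is
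$$\lesssim g+\sum_{\ell_\gamma\leq\ell_0}\int_{\R}\frac{\ell_\gamma\cosh\varrho}{(\ell_\gamma\cosh\varrho)^2}\,d\varrho\lesssim R(X).$$
The coarea formula, the Cauchy--Schwarz inequality and the conformal invariance of $D$ give $1\lesssim D(f)R(X)$.

Suppose the latter. For an inessential $q$, the components of $\{f=q\}$ bound discs that are nested or disjoint. The complement of the maximal closed discs is connected and misses the level set. These discs therefore cover $\{f>q\}$ or $\{f<q\}$, and their total flat area is at least $\alpha/5$. Carleman's inequality \cite{C} states that $(\oint|F||d\zeta|)^2\geq4\pi\iint|F|^2$ for a holomorphic function $F$ in a disc. Applied to $\omega=F\,d\zeta$, it shows that $\{f=q\}$ has flat length $\gtrsim\sqrt\alpha$. The coarea formula in the flat metric gives
$$\sqrt\alpha\lesssim\int_{\{f>0.6\}}|\nabla f|\lesssim\sqrt{\alpha D(f)},$$
so that $D(f)\gtrsim1$.
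\end{proof}

For a point $p\in X$, let $d(p)$ be the flat distance to the zeroes. Let $\iota(p)$ be the largest $r$ such that the ball $B(p,r)$ is an embedded Euclidean disc without zeroes. A {\em cylinder} is a maximal open flat cylinder, and its {\em modulus} is the ratio of the height to the circumference.

\begin{lemma}\label{cyl}
(i) The set $\{d<r\}$ has area at most $4\pi gr^2$.\\
(ii) If $K>2$, $d(p)\geq Kr$ and $\iota(p)<r$, then $p$ lies in a cylinder of modulus at least $K-2$.\\
(iii) There is an absolute $C_1\geq1$ with the following property. Let $0<\e\leq1$, $M>1$ and $\e^2e^{2t}\geq C_1R(X)$. Then for each point $p$ the set of $s\in[0,\e]$ such that $p$ lies in a cylinder of $a_th_sX$ of modulus at least $M$ has measure at most $3\e M^{-1/2}$.
\end{lemma}

\begin{proof}
Part (i) holds because the cone angles at the zeroes add up to at most $2\pi(4g-4)$.

In (ii), the exponential map at $p$ is a local translation on the disc of radius $Kr$, and it identifies two points that differ by a vector $b$ with $0<|b|<2r$. By continuation it identifies all pairs of points of this disc that differ by $b$. We obtain a strip of parallel closed geodesics of length at most $|b|$, and the width of the strip is $2(K-2)r$.

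In (iii), the cylinders are the same sets for all $s$ and $t$. A cylinder with area $a$ and core vector $b$ on $X$ has modulus $a/|a_th_sb|^2$ on $a_th_sX$. Two distinct cylinders through $p$ cross each other, so the circumference of each is at least the height of the other, and the product of their moduli is at most 1. Thus the intervals
$$I=\{s\in[0,\e]:\ |a_th_sb|^2<a\}$$
that correspond to the cylinders through $p$ are disjoint. On $X$ the modulus is at most $\pi/\ell_\gamma\lesssim R(X)$, where $\gamma$ is the core curve. Moreover, $\max(|a_tb|,|a_th_\e b|)\gtrsim\e e^t|b|$. For large $C_1$ it follows that $I\neq[0,\e]$, so a non-empty $I$ has an endpoint where $|a_th_sb|=\sqrt a$. Let $J\subset I$ be the interval where $|a_th_sb|\leq\sqrt{a/M}$. Since $a_th_sb$ is an affine function of $s$, we get $1\leq M^{-1/2}(1+2|I|/|J|)$, and so $|J|\leq3M^{-1/2}|I|$. Summing over the cylinders gives (iii).
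\end{proof}

\section{Energy function}

For $0<w\leq0.05$ put
\begin{equation}\label{beta}
\beta(q)=q+\frac1{120}\int_0^q\frac{w^{1/2}\,dq'}{\left(w^2+(q'-0.8)^2\right)^{3/4}}\,.
\end{equation}
Since $\int_\R(1+q^2)^{-3/4}dq<6$, we have
\begin{equation}\label{beta2}
0\leq\beta(q)-q\leq0.05\quad\text{for }q\geq0,\qquad\beta'(q)\gtrsim1/w\quad\text{for }|q-0.8|\leq w.
\end{equation}
Furthermore, $\beta'\geq1$, and both $\beta'$ and $\beta''$ are bounded. Let $\Psi$ be the primitive of $\beta$ with $\Psi(0)=0$. For a measurable set $A\subset S$ and a number $\Lambda>0$ we define the {\em energy function} on the Teichm\"uller disc by
$$E_\Lambda(\tau)=\min_{\phi\in W^{1,2}}\left(\frac12D_\tau(\phi)+\Lambda\int\big(\Psi(\phi)-\one_A\phi\big)\right).$$
Taking $\phi=0$ for the upper bound, and using $\Psi(q)\geq q^2/2$ for the lower one, we see that
\begin{equation}\label{bounded}
-\Lambda|A|/2\leq E_\Lambda(\tau)\leq0.
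\end{equation}
The functional is strictly convex and coercive. Its minimizer $\phi=\phi_{\Lambda,\tau}$ is the unique weak solution of
\begin{equation}\label{euler}
-\Delta_\tau\phi+\Lambda\beta(\phi)=\Lambda\one_A,
\end{equation}
where $\Delta_\tau$ is the flat Laplacian of $X_\tau$. Since $W^{1,2}\subset L^4$, the left-hand side is a $C^1$ map of $(\Lambda,\tau,\phi)$ to the dual of $W^{1,2}$. Its derivative in $\phi$ is invertible because $\beta'\geq1$. By the implicit function theorem, $\phi_{\Lambda,\tau}$ is a $C^1$ function of $(\Lambda,\tau)$ with values in $W^{1,2}$, and $E_\Lambda$ is of class $C^2$.

Let $\LL=\sigma^2(\p_s^2+\p_\sigma^2)$ be the hyperbolic Laplacian in the variable $\tau$.

\begin{lemma}\label{lap}
For each $\tau$ there is a complex-valued function $V\in W^{1,2}$ such that
\begin{equation}\label{LE}
\LL E_\Lambda(\tau)=4\int|\p\phi-\pb V|^2+\Lambda\int\beta'(\phi)|V|^2,
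\end{equation}
where $\phi=\phi_{\Lambda,\tau}$, and $\p,\pb$ are the derivatives in the flat coordinate of $X_\tau$. In particular, $E_\Lambda$ is subharmonic, and
\begin{equation}\label{budget}
\int_0^\infty\!\!\int_0^1\LL E_\Lambda(s+ie^{-2t})\,ds\,dt\lesssim\Lambda|A|.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $X$ by $X_\tau$ changes the parameter by a real affine map, which preserves $\LL$. So we may compute at $\tau=i$. There (\ref{dir}) gives
$$\p_\sigma D_\tau(\phi)=\int(\phi_x^2-\phi_y^2),\qquad\p_sD_\tau(\phi)=-2\int\phi_x\phi_y,\qquad\LL D_\tau(\phi)=2D(\phi)$$
for a fixed $\phi$. Let $\psi$ and $\chi$ be the derivatives of the minimizer in $\sigma$ and $s$, and put
$$N=\int\big(\phi_x(\psi_x-\chi_y)-\phi_y(\psi_y+\chi_x)\big).$$
By minimality, the first derivatives of $E_\Lambda$ are those of $\frac12D_\tau$ with $\phi$ held fixed. Differentiating again, we get $\LL E_\Lambda=D(\phi)+N$. Next, differentiate the weak form of (\ref{euler}) in $\sigma$ and in $s$, test the two equations against $\psi$ and $\chi$ respectively, and add them:
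$$0=N+D(\psi)+D(\chi)+\Lambda\int\beta'(\phi)(\psi^2+\chi^2).$$
As $\int d\psi\wedge d\chi=0$, we have
$$D(\psi)+D(\chi)=\int\big((\psi_x-\chi_y)^2+(\psi_y+\chi_x)^2\big).$$
Combining these three identities, we obtain
$$\LL E_\Lambda=\int\big((\phi_x+\psi_x-\chi_y)^2+(\phi_y-\psi_y-\chi_x)^2\big)+\Lambda\int\beta'(\phi)(\psi^2+\chi^2).$$
This is (\ref{LE}) with $V=-\psi-i\chi$.

Let $G(\tau)=\log\left|\frac{\tau+2i}{\tau-2i}\right|$ be the Green function of the upper half-plane. The Riesz representation and (\ref{bounded}) give $\iint G\,\LL E_\Lambda\,\sigma^{-2}ds\,d\sigma\leq\pi\Lambda|A|$. Since $G\gtrsim\sigma$ on $[0,1]\times(0,1]$ and $d\sigma/\sigma=-2\,dt$, we get (\ref{budget}).
\end{proof}

In the next two lemmas $\tau$ is fixed and is omitted from the notation. Put $P_\Lambda=\Lambda(\Lambda-\Delta)^{-1}$. This operator preserves positivity, constants and integrals. Part (ii) below is a form of the $L^1$ estimate of Brezis and Strauss \cite{BS}.

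\begin{lemma}\label{sol}
(i) We have $0\leq\phi_\Lambda\leq1$ and $P_\Lambda\one_A-0.05\leq\phi_\Lambda\leq P_\Lambda\one_A$.\\
(ii) The derivative $\dot\phi=\Lambda\,\p\phi_\Lambda/\p\Lambda$ satisfies $\int\beta'(\phi_\Lambda)|\dot\phi|\leq2|A|$.
\end{lemma}

\begin{proof}
Testing (\ref{euler}) against $\min(\phi,0)$ shows that $\phi\geq0$. Now (i) follows from (\ref{beta2}) and the identity $\phi=P_\Lambda\one_A-P_\Lambda(\beta(\phi)-\phi)$.

Differentiation of (\ref{euler}) gives $-\Delta\dot\phi+\Lambda\beta'(\phi)\dot\phi=\Lambda(\one_A-\beta(\phi))$. Test this equation against $\tanh(n\dot\phi)$, discard the non-negative gradient term, and let $n\to\infty$. We get $\int\beta'(\phi)|\dot\phi|\leq\|\one_A-\beta(\phi)\|_1$. Finally, $\beta(\phi)\geq0$, and $\int\beta(\phi)=|A|$ by (\ref{euler}).
\end{proof}

Since $\Delta\phi_\Lambda$ is bounded, $\phi_\Lambda$ is of class $C^1$ away from the zeroes. We now bound the right-hand side of (\ref{LE}) from below using a single Euclidean disc.

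\begin{lemma}\label{local}
There are absolute constants $\delta\in(0,1/2)$ and $K_0\geq1$ with the following property. Suppose that
\begin{equation}\label{dense}
\iota(p)\geq r,\qquad|B(p,r)\setminus A|\leq\delta\pi r^2.
\end{equation}
(i) If $\Lambda r^2=K_0$, then $\phi_\Lambda(p)\geq0.9$.\\
(ii) If $w\leq\Lambda r^2\leq K_0$ and $|\phi_\Lambda(p)-0.8|\leq w$, then $\LL E_\Lambda\gtrsim w^{1/2}(\Lambda r^2)^{3/2}$.
\end{lemma}

\begin{proof}
Rescale $B(p,r)$ to the unit disc $\DD$ with coordinate $\zeta$, and put $\kappa=\Lambda r^2$. We write $\DD_\rho=\{|\zeta|<\rho\}$, and take all derivatives and integrals in this proof with respect to $\zeta$.

(i) Let $G_\kappa$ be the Green function of $\kappa-\Delta$ in $\DD$ with zero boundary values and pole at 0. By the maximum principle, $P_\Lambda\one_A(p)\geq\int_{A\cap\DD}\kappa G_\kappa$. The integral of $\kappa G_\kappa$ over $\DD$ tends to 1 as $\kappa\to\infty$. Choose $K_0$ so that it exceeds $0.97$ for $\kappa=K_0$. For small $\delta$ we then have $P_\Lambda\one_A(p)\geq0.95$, and Lemma \ref{sol} (i) applies.

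(ii) Put $\Phi=(\phi_\Lambda-0.8)/\kappa$ and $W=V/\kappa$. Then $|\Phi(0)|\leq1$ and $\Delta\Phi=\beta(\phi_\Lambda)-\one_A$, so that $|\Delta\Phi|\leq2$. Since $w\leq\kappa$, formula (\ref{beta}) gives $\beta'(\phi_\Lambda)\gtrsim w^{1/2}\kappa^{-3/2}(1+\Phi^2)^{-3/4}$. Restricting the integrals in (\ref{LE}) to the disc, we get
$$\LL E_\Lambda\gtrsim w^{1/2}\kappa^{3/2}\,{\mathcal I},\qquad{\mathcal I}=\int_\DD\left(|\p\Phi-\pb W|^2+\frac{|W|^2}{(1+\Phi^2)^{3/4}}\right).$$
We have to show that ${\mathcal I}\gtrsim1$, and may assume that ${\mathcal I}\leq1$.

First we bound $\Phi$. The quantity $M(\rho)=1+\sup_{\DD_\rho}|\Phi|$ is finite for all $\rho\leq1$, and
\begin{equation}\label{Wb}
\|W\|_{L^2(\DD_\rho)}\leq M(\rho)^{3/4}\,{\mathcal I}^{1/2}.
\end{equation}
Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ is the logarithmic potential of $\one_\DD\Delta\Phi$ and $\Phi_1$ is harmonic. The $C^1$-norm of $\Phi_0$ in $\DD$ is $\lesssim1$. Let $|\zeta|<\rho<\rho'\leq1$ and $b=\rho'-\rho$. Take a standard bump function $\chi\geq0$ of integral 1 that is radial about $\zeta$ and supported within distance $b$ of $\zeta$. By the mean value property,
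$$\p\Phi_1(\zeta)=\int\chi\,(\p\Phi-\pb W)-\int W\,\pb\chi-\int\chi\,\p\Phi_0.$$
As $\|\chi\|_2\lesssim b^{-1}$ and $\|\nabla\chi\|_2\lesssim b^{-2}$, it follows from (\ref{Wb}) that
\begin{equation}\label{grad}
\sup_{\DD_\rho}|\nabla\Phi|\lesssim(\rho'-\rho)^{-2}M(\rho')^{3/4}.
\end{equation}
The same bound holds for $M(\rho)$ because $|\Phi(0)|\leq1$. For $\rho_j=1-2^{-j-1}$ this reads $M(\rho_j)\leq C4^jM(\rho_{j+1})^{3/4}$. Iterating and using $M(1)<\infty$, we obtain
$$M(1/2)\leq\prod_{j\geq0}(C4^j)^{(3/4)^j}\lesssim1.$$

By (\ref{grad}), $|\nabla\Phi|\lesssim1$ in $\DD_{1/4}$. Since $\phi_\Lambda(p)\leq0.85$ and $\kappa\leq K_0$, there is an absolute radius $\rho_*\leq1/4$, independent of $\delta$, such that $\phi_\Lambda\leq0.87$ in $\DD_{\rho_*}$. In this disc $\beta(\phi_\Lambda)\leq0.92$. Fix a smooth $\chi\geq0$ of integral 1 supported in $\DD_{\rho_*}$. For small $\delta$ we have $\int_A\chi\geq0.97$, and therefore
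$$0.05\leq-\int\chi\,\Delta\Phi=4\int\pb\chi\,(\p\Phi-\pb W)-4\int W\,\pb^2\chi\lesssim{\mathcal I}^{1/2}.$$
The last step uses (\ref{Wb}) with $\rho=1/2$.
\end{proof}

From now on $\delta$ and $K_0$ are fixed. A point that satisfies (\ref{dense}) in the metric of $X_\tau$ will be called an {\em $r$-interior point of $A$ on $X_\tau$}. The following theorem limits the time during which a given set can have many such points.

\begin{theorem}\label{mix}
Let $X$ be a translation surface of genus $g\geq2$ and area one. Let $0<|A|\leq1/2$, $r>0$ and $R_0\geq2$. Denote by $\Omega$ the set of $(s,t)\in[0,1]\times[0,\infty)$ such that $R(X_\tau)\leq R_0$ and the $r$-interior points of $A$ on $X_\tau$ have total area at least $|A|/2$. Then
$$\iint_\Omega ds\,dt\lesssim\frac{R_0|A|^2}{r^4}\,.$$
\end{theorem}

\begin{proof}
We may assume that $\Omega$ is not empty, so that $r^2\leq|A|$. For a small absolute $c_0\leq0.1$ put
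$$\Lambda_0=\frac{c_0}{R_0|A|}\,,\qquad\Lambda_1=\frac{K_0}{r^2}\,,\qquad w=\Lambda_0r^2\leq0.05.$$
We use this $w$ in (\ref{beta}).

Fix $(s,t)\in\Omega$. The function $f=P_{\Lambda_0}\one_A$ on $X_\tau$ has $\|f\|_1=|A|$ and $D_\tau(f)\leq\Lambda_0\int_Af\leq c_0/R_0$. If $c_0$ is small, Lemma \ref{cap} shows that $|\{f>0.7\}|<|A|/4$. Hence the set $Y$ of $r$-interior points at which $f\leq0.7$ has area at least $|A|/4$. By Lemmas \ref{sol} (i) and \ref{local} (i),
$$\phi_{\Lambda_0}\leq0.7\quad\text{and}\quad\phi_{\Lambda_1}\geq0.9\quad\text{on }Y.$$
So the value of $\phi_\Lambda$ at every point of $Y$ crosses the interval $[0.8-w,0.8+w]$ as $\Lambda$ grows. We claim that these crossings cannot all take place in a short range of $\log\Lambda$.

Let $\vartheta$ be a smooth function that equals 0 to the left of this interval and 1 to the right of it, with $0\leq\vartheta'\leq1/w$. By (\ref{beta2}), $\vartheta'\lesssim\beta'$. The function $F(\Lambda)=\int_Y\vartheta(\phi_\Lambda)$ is of class $C^1$, and $F(\Lambda_1)-F(\Lambda_0)=|Y|\geq|A|/4$. On the other hand, $|\Lambda F'(\Lambda)|\lesssim|A|$ by Lemma \ref{sol} (ii). Therefore the set of $\Lambda\in[\Lambda_0,\Lambda_1]$ with $F'(\Lambda)\neq0$ has measure $\gtrsim1$ with respect to $d\Lambda/\Lambda$.

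For each such $\Lambda$ there is a point $p\in Y$ with $|\phi_\Lambda(p)-0.8|\leq w$, so Lemma \ref{local} (ii) applies. Since $\LL E_\Lambda\geq0$ for all $\Lambda$, we conclude that
$$\int_{\Lambda_0}^{\Lambda_1}\frac{\LL E_\Lambda(\tau)}{w^{1/2}(\Lambda r^2)^{3/2}}\,\frac{d\Lambda}\Lambda\gtrsim1\qquad\text{for }(s,t)\in\Omega.$$
Integrating over $\Omega$ and applying (\ref{budget}), we get
$$\iint_\Omega ds\,dt\lesssim\frac{|A|}{w^{1/2}r^3}\int_{\Lambda_0}^\infty\frac{d\Lambda}{\Lambda^{3/2}}=\frac{2|A|}{\Lambda_0r^4}=\frac{2R_0|A|^2}{c_0r^4}\,.$$
\end{proof}

\section{Spectral gap}

We are ready to estimate the second exponent.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that for every $g\geq2$ and every ergodic $SL(2,\R)$-invariant probability measure $\nu$ on the moduli space of translation surfaces of genus $g$ and area one,
\begin{equation}\label{gap}
\lambda_2(\nu)\leq1-\frac{c}{g^3\log g}\,.
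\end{equation}
\end{theorem}

\begin{proof}
We use absolute constants $K\geq10$ (large), $\e$ and $\eta$ (small), and $C_2$ (large), chosen in this order. Put
$$R_0=C_\e\,g\log g,\qquad T=C_2\,g^3\log g,\qquad Q=[0,\e]\times[T,2T],$$
with $C_\e\geq2$ as in Lemma \ref{short}. For large $C_2$ we have $\e^2e^{2T}\geq C_1R_0$, and in particular $e^{-2T}\leq\e$. We assume that $(1-\lambda_2)T\leq\e$ and derive a contradiction. This will prove (\ref{gap}) with $c=\e/C_2$.

{\em Step 1: a class of almost maximal growth.} Let
$$E^+(X)=\Big\{v\in H_0:\ \limsup_{t\to+\infty}\frac1t\log\|v\|_{a_{-t}X}\leq-\lambda_2\Big\}.$$
The measure $\nu$ is ergodic for $a_t$ by the Mautner phenomenon. For almost every $X$, the space $E^+(X)$ is the Oseledets subspace of $H_0$ with exponent $\lambda_2$. Denote its dimension by $k$. Since $a_{-t}h_s=h_{se^{-2t}}a_{-t}$, we have $E^+(h_sX)=E^+(X)$.

Fix $(s,t)\in Q$, and let $b_1,\dots,b_k$ be the singular values of the identity map of $E^+(X)$ from the norm $\|\cdot\|_X$ to the norm $\|\cdot\|_{X_\tau}$. Each $b_i$ is at most $e^{t+\e}$. The passage from $X$ to $h_sX$ changes the logarithm of the volume in $E^+$ by at most $k\e$. The passage from $h_sX$ to $a_th_sX$ increases it by $k\lambda_2t$ on average over $\nu$. Hence $\int\sum\log b_i\,d\nu\geq k(\lambda_2t-\e)$.

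Let $v$ be uniformly distributed on the unit sphere of $E^+(X)$. By concavity of the logarithm, the mean of $\log\|v\|_{X_\tau}$ over $v$ is at least $\frac1k\sum\log b_i$. Thus the three non-negative terms of
$$\Theta=\big(t+\e-\log\|v\|_{X_\tau}\big)+\one_{\{R(X_\tau)>R_0\}}+\one_{\{R(X)>R_0\}}$$
have means over $(X,v)$ at most $4\e$, $\e$ and $\e$. We fix a pair $(X,v)$ for which the average of $\Theta$ over $Q$ is at most $6\e$. Then $\Theta\leq12\e<1$ on a set $Q'\subset Q$ of at least half the measure of $Q$. In particular, $R(X)\leq R_0$. On $Q'$ we have $R(X_\tau)\leq R_0$ and $e^{-t}\|v\|_{X_\tau}\geq1-11\e$.

Let $u$ and $u_\tau$ be as in Lemma \ref{hodge}. Then $\int u\,u_\tau\geq1-13\e$ on $Q'$. Both functions have $L^2$-norm at most 1, so
\begin{equation}\label{close}
\|u\|_2\geq1-13\e,\qquad\|u-u_\tau\|_2^2\leq26\e\quad\text{for }(s,t)\in Q'.
\end{equation}
Moreover, $\int u=0$ because $v\in H_0$.

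{\em Step 2: oscillation of $u$ on discs.} Let $(s,t)\in Q'$. From now on the balls and the functions $d$ and $\iota$ refer to the metric of $X_\tau$. Consider the maximal operator
$$\MM F(p)=\sup_{0<r\leq\iota(p)/5}\frac1{\pi r^2}\int_{B(p,r)}|F|.$$
The balls in this definition satisfy $|B(p,5r)|=25|B(p,r)|$. By the Vitali covering lemma and interpolation, $\|\MM F\|_2\lesssim\|F\|_2$.

The function $u_\tau$ is harmonic on $X_\tau$ away from the zeroes. If $\iota(p)\geq Kr$, the gradient estimate in $B(p,Kr/5)$ gives $|u_\tau-u_\tau(p)|\leq CK^{-1}\MM u_\tau(p)$ on $B(p,r)$. Consequently,
\begin{equation}\label{osc}
\frac1{\pi r^2}\int_{B(p,r)}|u-u(p)|\leq H_\tau(p)\qquad\text{whenever }\iota(p)\geq Kr,
\end{equation}
where $H_\tau=|u-u_\tau|+\MM(u-u_\tau)+CK^{-1}\MM u_\tau$. By (\ref{close}),
\begin{equation}\label{H}
\|H_\tau\|_2\lesssim\sqrt\e+K^{-1}.
\end{equation}

{\em Step 3: a level set that stays unmixed.} Let $m$ be a median of $u$. As $\int u=0$, we have $\|u-m\|_2\geq\|u\|_2$. Replacing $v$ by $-v$ if necessary, we may therefore assume that $U=\max(u-m,0)$ satisfies $\|U\|_2\geq1/2$. For $q>0$ put
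$$A_q=\{U>q\},\qquad r_q=\eta\sqrt{|A_q|/g}.$$
Then $|A_q|\leq1/2$. On the set of pairs $(p,q)$ with $p\in A_q$ consider the probability measure
$$d\mu=\|U\|_2^{-2}\;2q\,dq\,dx\,dy.$$
Call a pair {\em bad} for $(s,t)\in Q'$ if $p$ is not an $r_q$-interior point of $A_q$ on $X_\tau$. Each bad pair satisfies one of the following conditions:
\begin{itemize}
\item[(a)] $d(p)<K^2r_q$;
\item[(b)] $p$ lies in a cylinder of $X_\tau$ of modulus at least $K-2$;
\item[(c)] $U(p)-q<H_\tau(p)/\delta$.
\end{itemize}
Indeed, if (a) and (b) fail, then $\iota(p)\geq Kr_q$ by Lemma \ref{cyl} (ii). A bad pair then has $|B(p,r_q)\setminus A_q|>\delta\pi r_q^2$. Outside $A_q$ we have $|u-u(p)|\geq U(p)-q$, so (\ref{osc}) implies (c).

We estimate the measure of each kind of pair. By Lemma \ref{cyl} (i), the points that satisfy (a) for a given $q$ have area at most $4\pi K^4\eta^2|A_q|$. So the pairs (a) have $\mu$-measure at most $4\pi K^4\eta^2$. Lemma \ref{cyl} (iii) applies for all $t\geq T$, because $R(X)\leq R_0$. It shows that the $\mu$-measure of the pairs (b), averaged over $Q'$, is at most $6(K-2)^{-1/2}$. By (\ref{H}), the pairs (c) have $\mu$-measure at most
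$$\frac2{\delta\|U\|_2^2}\int UH_\tau\lesssim\sqrt\e+K^{-1}.$$
Choose $K$, $\e$ and $\eta$ so that these three bounds add up to at most $1/4$.

By Fubini's theorem there is a level $q$ with $|A_q|>0$ for which the proportion of bad points in $A_q$, averaged over $Q'$, is at most $1/4$. This proportion is then at most $1/2$ on at least half of $Q'$, that is, on a set of measure at least $\e T/4$. That set is contained in the set $\Omega$ of Theorem \ref{mix} for $A=A_q$ and $r=r_q$. Hence
$$\frac{\e T}4\lesssim\frac{R_0|A_q|^2}{r_q^4}=\frac{C_\e}{\eta^4}\,g^3\log g.$$
The implied constant does not depend on $C_2$, so this is impossible for large $C_2$.
\end{proof}

\section{Individual surfaces and quadratic differentials}

Theorem \ref{main} is uniform in the measure, so it can be applied to a surface whose orbit closure is not known. By \cite{EMM}, the closure of the $SL(2,\R)$-orbit of any surface $X$ is the support of an ergodic affine invariant probability measure $\nu_X$. Chaika and Eskin \cite{CE} proved that, for every $X$ and almost every $\theta$, the singular values of the cocycle along $a_tk_\theta X$ grow with the Lyapunov exponents of $\nu_X$. Together with (\ref{gap}), this gives the following statement.

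\begin{corollary}
For every translation surface $X$ of genus $g\geq2$, for almost every $\theta$ and for all $v\in H_0$,
$$\limsup_{t\to+\infty}\frac1t\log\|v\|_{a_tk_\theta X}\leq1-\frac{c}{g^3\log g}\,.$$
\end{corollary}

For example, the unfolding of a polygon with $n$ vertices and angles in $\frac\pi N{\mathbb Z}$ has genus at most $nN/2$. The gap for a rational billiard is thus bounded below by a negative power of $nN$.

Consider next an ergodic invariant probability measure on a stratum of quadratic differentials that have at most simple poles and are not global squares. Let $\hat g$ be the genus of the orienting double cover. The cohomology of the cover splits into an even and an odd part, with non-negative exponents $\lambda_1^+\geq\lambda_2^+\geq\dots$ and $1=\lambda_1^-\geq\lambda_2^-\geq\dots$ (cf. \cite{EKZ}). Taken together, these are the exponents of an ergodic invariant measure on translation surfaces of genus $\hat g$, to which Theorem \ref{main} applies.

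\begin{corollary}
If $\hat g\geq2$, then all the exponents $\lambda_i^\pm$ other than $\lambda_1^-$ are at most $1-c/(\hat g^3\log\hat g)$.
\end{corollary}

\begin{remark}
{\rm Let $\Gamma_g$ be the infimum of $1-\lambda_2$ over all ergodic $SL(2,\R)$-invariant probability measures in genus $g$. By \cite{EKMZ}, the hyperelliptic component of the stratum with two zeroes of order $g-1$ has $\lambda_2\geq1-1/g$. Therefore
$$\frac{c}{g^3\log g}\leq\Gamma_g\leq\frac1g\,,$$
and $\log(1/\Gamma_g)$ has order $\log g$. In our lower bound, the factor $g\log g$ is the bound of Lemma \ref{short} for $R(X)$. The factor $g^2$ appears because Lemma \ref{local} uses only one disc, of relative area about $1/g$, for each value of $\Lambda$. We do not claim that the exponent 3 is optimal.}
\end{remark}

\end{document}
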